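\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{assumption*}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A derivation of Cherenkov friction]{A coherent state derivation of Cherenkov friction for a particle interacting with a massless Bose field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-relativistic quantum particle coupled to a massless Bose field is shown to slow down to at most the propagation speed of the field. The result holds for the Nelson and Pauli--Fierz models in dimension three, for any non-zero coupling constant and any initial state. The proof compares a retarded and an advanced coherent state of the soft modes.
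\end{abstract}

\maketitle

\section{Introduction}

This article concerns a quantum particle with kinetic energy $p^2/2$, coupled to a massless Bose field whose waves travel at speed $1$. Nothing in the kinematics bounds the velocity of the particle, and without coupling it keeps whatever velocity it was given. With the coupling, a particle faster than the waves is expected to emit Cherenkov radiation until it is no longer faster. We prove that this deceleration takes place. For every $c>1$ and every initial state, the probability of finding the particle outside the ball of radius $ct$ tends to zero as $t\to\infty$. The coupling constant is any non-zero number, and the energy is not restricted.

The method comes from Breteaux's derivation of the linear Boltzmann equation in a Gaussian random field \cite{Br}. He represents the field in a Fock space, rescales its variables by a parameter $\varepsilon$, moves to the frame of the particle and neglects the quartic part of the Hamiltonian. What remains is solved by coherent states. That approximation is controlled for short times, and long times are reached by renewing the field by hand. We apply it only to modes of wavelength $1/\varepsilon$, and only in a stationary state which has the largest mean velocity allowed at its energy. There it becomes exact as $\varepsilon\to0$, whatever the coupling. If this velocity exceeds $1$, the motion itself renews the field, because the particle keeps entering a region which its own waves have not reached. This forces the soft modes into the retarded coherent state. With time reversed, the same argument forces them into the advanced one. The two states differ by the Cherenkov wave, which is a contradiction.

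Friction by emission of waves has been investigated in classical and in quantum models. On the classical side, Bruneau and De Bi\`evre \cite{BDB} derived linear friction in a medium of vibrating membranes. Fr\"ohlich and Gang \cite{FG} proved that a supersonic tracer in a Bose gas, described in the mean field limit, decelerates to the speed of sound. On the quantum side the closest work is that of De Roeck, Fr\"ohlich and Pizzo \cite{DFP}. They showed, for the Nelson model at small coupling, that no regular mass shell survives near the superluminal part of the free one. De Bi\`evre, Faupin and Schubnel \cite{DFS} later obtained absolutely continuous spectrum at non-zero total momentum for the quantized membrane model, under infrared and smallness conditions. Both results are spectral, and neither controls the motion of the particle. The scattering theories of Fr\"ohlich, Griesemer and Schlein \cite{FGS}, Pizzo \cite{Pi} and Chen, Fr\"ohlich and Pizzo \cite{CFP} work at energies or momenta for which the particle is slower than light from the outset. Maximal velocity estimates of Sigal--Soffer type, as in \cite{APSS}, give a speed which grows with the energy. The bound of Bony, Faupin and Sigal \cite{BFS} concerns the photons emitted by a bound system. To our knowledge the deceleration had not been established in either of our two models, for any value of the coupling.

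\subsection*{Remarks}

Besides \cite{Br}, we borrow several ideas. The change of frame is that of Lee, Low and Pines \cite{LLP}. That soft bosons see a classical current goes back to Bloch and Nordsieck \cite{BN}, and that they record the velocity is the mechanism of Buchholz's argument \cite{Bu}. Maximizing an average over invariant states is the device of ergodic optimization \cite{Je}. We split the Fock space as Derezi\'nski and G\'erard do \cite{DG}, and our exponentially weighted commutator estimate is in the spirit of Froese and Herbst \cite{FH}.

The result has limits. The proof is by contradiction and gives no estimate of the time needed to slow down. We bound the velocity but do not show that $x/t$ converges. We also use the physical infrared behaviour $|k|^{-1/2}$ of the coupling, so infrared regularized models, such as an impurity coupled to Bogoliubov phonons, are not covered.

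\subsection*{Outline of the article}

Section~\ref{s:model} contains the models, the theorem and a sketch of its proof. In Section~\ref{s:max} we construct a stationary state of maximal velocity and show that slow observables see this velocity as a number. Section~\ref{s:soft} isolates the soft modes and derives an approximated equation for them. Its coherent solutions are studied in Section~\ref{s:app} and compared with the true state in Section~\ref{s:comp}. The theorem is proved in Section~\ref{s:end}.

\section{Model and result}\label{s:model}

\subsection{The model}

Let $\Gamma(\mathfrak h)$ be the symmetric Fock space over a Hilbert space $\mathfrak h$. We write $a(f)$, $a^*(f)$ for the annihilation and creation operators, $\phi(f)=a(f)+a^*(f)$ for the field and $\dG$ for the second quantization. Scalar products are antilinear on the left. Latin indices run over $1,2,3$ and the index $\mu$ over $0,1,2,3$. We treat two cases together.
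\begin{itemize}
\item In the \emph{Nelson model}, $\mathfrak h=L^2(\R^3_k;\C)$, $\pi_0=1$ and $\pi_j=0$.
\item In the \emph{Pauli--Fierz model}, $\mathfrak h=\{f\in L^2(\R^3_k;\C^3):k\cdot f(k)=0\}$, $\pi_0=0$ and $\pi_j(k)=e_j-k\,k_j/|k|^2$.
\end{itemize}
The form factors are $g_\mu(k)=\varphi(k)|k|^{-1/2}\pi_\mu(k)$.

\begin{assumption*}
The function $\varphi$ is real and radial, and $\int(|k|+|k|^{-2})\varphi(k)^2\dd k<\infty$. There are $c_0,k_0>0$ such that $|\varphi(k)|\geq c_0$ for $|k|\leq2k_0$.
\end{assumption*}

The coupling constant is part of $\varphi$. For instance, $\varphi$ may be any non-zero real multiple of the indicator function of a ball centered at $0$, or the Fourier transform of a smooth, radial, compactly supported charge distribution with non-zero total charge.

On $\mathcal H=L^2(\R^3_x)\otimes\Gamma(\mathfrak h)$ we set $p=-i\nabla_x$, $H_f=\dG(|k|)$ and
\[
H=\tfrac12\sum_jv_j^2+K\,,\qquad v_j=p_j-\phi(e^{-ik\cdot x}g_j)\,,\qquad K=H_f+\phi(e^{-ik\cdot x}g_0)\,.
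\]
Thus $v=i[H,x]$ is the velocity. The operator $H$ is bounded below and self-adjoint on $D(p^2)\cap D(H_f)$. For the Nelson model this follows from the Kato--Rellich theorem. For the Pauli--Fierz model with arbitrary coupling it is a theorem of Hiroshima \cite{Hi}; see also \cite{HH}, and \cite{Sp} for background. Since $\phi(e^{-ik\cdot x}g_0)$ is $H_f^{1/2}$-bounded,
\begin{equation}\label{e:energy}
\sum_j\|v_j\Psi\|^2+\|H_f^{1/2}\Psi\|^2\leq C\|\Psi\|_+^2\,,\qquad\|\Psi\|_+:=\|(1+|H|)^{1/2}\Psi\|\,.
\end{equation}
Rotations act unitarily on $\mathcal H$, commute with $H$ and transform $v$ as a vector.

\subsection{The main result}

Let $\Pi_E=\one_{(-\infty,E]}(H)$ and $\Psi_t=e^{-itH}\Psi$. The averaged velocity is
\[
\bar v_t=\frac1t\int_0^te^{isH}\,v\,e^{-isH}\dd s\,.
\]

\begin{thm}\label{t:main}
In both models the following holds for every $E\in\R$, every unit vector $n\in\R^3$ and every $c>1$.
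\begin{enumerate}
\item $\lim_{t\to\infty}\|\Pi_E\,n\cdot\bar v_t\,\Pi_E\|\leq1$.
\item There is a constant $C$ such that, for all $t\geq1$, $r\in\R$ and normalized $\Psi\in\Ran\Pi_E$,
\[
\big\|\one_{\{n\cdot x\geq r+ct\}}\Psi_t\big\|^2\leq\big\|\one_{\{n\cdot x\geq r\}}\Psi\big\|^2+\frac Ct\,.
\]
\item For every $\Psi\in\mathcal H$,
\[
\lim_{t\to\infty}\big\|\one_{\{|x|\geq ct\}}e^{-itH}\Psi\big\|=0\,.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Sketch of the Proof]
Points (2) and (3) follow from Point (1) by a propagation estimate. Suppose that the limit in Point (1) is a number $u>1$. We shall prove that
\begin{enumerate}
\item[(a)] there is a stationary state $\omega$ of bounded energy in which $v$ may be replaced by $ue_1$, when it multiplies a slow observable (Proposition~\ref{p:classical});
\item[(b)] the soft part of $\omega$ is almost stationary for the Hamiltonian of a field driven by a classical source of velocity $ue_1$ (Proposition~\ref{p:app});
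\item[(c)] the soft part of $\omega$ is therefore close to two coherent states, with parameters $z_t$ and $z_{-t}$ and $t$ large (Proposition~\ref{p:comp});
\item[(d)] these coherent states stay apart as $t\to\infty$ (Proposition~\ref{p:z}).
\end{enumerate}
The last two statements contradict each other.
\end{proof}

\begin{rem}
In the Nelson model $p+\dG(k)$ is conserved. If $\Psi\in\Ran\Pi_E$ is normalized and has mean total momentum $P$, Point (1) says that the time averaged momentum of the field is eventually within a distance $1+o(1)$ of $P$. A fast particle thus hands almost all of its momentum to the field.
\end{rem}

\begin{rem}
The theorem also holds for the Pauli--Fierz model with spin. The few changes are given in Remark~\ref{r:spin}.
\end{rem}

\section{Stationary states of maximal velocity}\label{s:max}

\subsection{Slow observables}

From now on we conjugate everything by $e^{ix\cdot\dG(k)}$. This leaves $x$, $H_f$ and the space $\mathcal Q=D(|p|)\cap D(H_f)\supset D(H)$ unchanged, and gives
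\[
v_j=p_j-\dG(k_j)-\phi(g_j)\,,\qquad K=H_f+\phi(g_0)\,.
\]

\begin{defn}
A bounded self-adjoint operator $Y$ is \emph{regular} if $Y\mathcal Q\subset\mathcal Q$ and the four commutators $[v_j,Y]$, $[K,Y]$, defined on $\mathcal Q$, are bounded. It is \emph{$\delta$-slow} if moreover $\|Y\|\leq1$ and these commutators have norm at most $\delta$.
\end{defn}

For regular $Y$ we have, as forms on $D(H)$,
\begin{equation}\label{e:comm}
i[H,Y]=\tfrac12\sum_j\big(v_j\,i[v_j,Y]+i[v_j,Y]\,v_j\big)+i[K,Y]\,.
\end{equation}
By \eqref{e:energy}, a $\delta$-slow operator therefore satisfies
\begin{equation}\label{e:slow}
|\langle\Psi',[H,Y]\Psi\rangle|\leq C\delta\,\|\Psi'\|_+\|\Psi\|_+\,.
\end{equation}

\subsection{The maximal velocity at a given energy}

Set
\[
u_E(L)=\|\Pi_E\,n\cdot\bar v_L\,\Pi_E\|\,.
\]
This number is finite by \eqref{e:energy} and independent of the unit vector $n$ by rotation invariance. As $n$ and $-n$ give unitarily equivalent operators, it is the top of the spectrum of $\Pi_E\,n\cdot\bar v_L\,\Pi_E$. The function $L\mapsto Lu_E(L)$ is subadditive and locally bounded, so that
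\[
u(E):=\lim_{L\to\infty}u_E(L)=\inf_{L>0}u_E(L)
\]
exists. It is non-decreasing in $E$. The next lemma says that slow observables respect this speed limit.

\begin{lem}\label{l:limit}
Let $E<E'$ and $L>0$. There is a constant $C$ such that, for $\delta\leq1$, every $\delta$-slow $Z$, every unit vector $n$ and every normalized $\Psi\in\Ran\Pi_E$,
\[
\frac1L\int_0^L\big\langle Z\Psi_t,\big(n\cdot v-u_{E'}(L)\big)Z\Psi_t\big\rangle\dd t\leq C\delta\,.
\]
\end{lem}

\begin{proof}
Let $\Psi'\in\Ran(1-\Pi_{E'})$ be normalized and set
\[
F(s)=\langle e^{-s(H-E)}\Psi',Ze^{s(H-E)}\Psi\rangle\,.
\]
Then $F(+\infty)=0$, and \eqref{e:slow} gives $|F'(s)|\leq C\delta(1+s^{-1/2})e^{-s(E'-E)/2}$. Hence $\|(1-\Pi_{E'})Z\Pi_E\|\leq C\delta$. By \eqref{e:slow} we also have $\|[H,\Pi_{E'}Z\Pi_E]\|\leq C\delta$. With $\Phi=\Pi_{E'}Z\Psi$ it follows that
\[
\|Z\Psi_t-\Phi_t\|\leq C\delta\qquad\text{for }0\leq t\leq L\,.
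\]
The vectors $v_jZ\Psi_t$ and $v_j\Phi_t$ are uniformly bounded. So we may replace $Z\Psi_t$ by $\Phi_t$ in the integral, with an error $C\delta$. The new integral is non-positive by the definition of $u_{E'}(L)$.
\end{proof}

\subsection{The velocity as a classical variable}

Suppose that Point (1) of Theorem~\ref{t:main} fails. As $u(\cdot)$ is monotone, we can fix $E$ such that
\begin{equation}\label{e:hyp}
u:=u(E)>1\qquad\text{and}\qquad u(\cdot)\text{ is continuous at }E\,.
\end{equation}
This hypothesis remains in force until it is refuted in Section~\ref{s:end}.

For each integer $l\geq1$ choose a normalized $\Psi^l\in\Ran\Pi_E$ with $\langle\Psi^l,e_1\cdot\bar v_l\,\Psi^l\rangle\geq u_E(l)-1/l$. For a bounded form $X$ on $\Ran\Pi_E$, let
\[
\omega(X)=\lim_{l}\frac1l\int_0^l\langle\Psi^l_t,X\Psi^l_t\rangle\dd t\,,
\]
where the limit is taken along a fixed free ultrafilter. The functional $\omega$ is linear, positive and normalized. It need not be normal, and we shall only use its finite additivity. It is unchanged when $X$ is averaged along the dynamics over a finite time, and $\omega(i[H,X])=0$. In particular $n\cdot\omega(v)=\omega(n\cdot\bar v_L)\leq u_E(L)$ for all $n$ and $L$, so $|\omega(v)|\leq u$. Since $\omega(v_1)=u$, we have
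\[
\omega(v)=ue_1\,.
\]

\begin{prop}\label{p:classical}
There is a function $\kappa$ with $\lim_{\delta\to0}\kappa(\delta)=0$ such that every $\delta$-slow $Y$ satisfies
\[
\big|\re\omega(vY)-u\,\omega(Y)\,e_1\big|\leq\kappa(\delta)\,.
\]
\end{prop}

\begin{proof}
The point is that $ue_1$ is an extreme point of the ball of radius $u$. Let $\alpha\in(0,1)$. By \eqref{e:hyp} there are $E'>E$ and $L$ with $u_{E'}(L)\leq u+\alpha$. Choose a real polynomial $q$ with $|q(s)|\leq1$ and $|q(s)^2-s|\leq\alpha$ on $[0,1]$. Put $X_\pm=(1\pm Y)/2$. The operators $Z_\pm=q(X_\pm)$ are $C_\alpha\delta$-slow. For small $\delta$, Lemma~\ref{l:limit} gives
\[
\omega(Z_\pm\,n\cdot v\,Z_\pm)\leq(u+\alpha)\,\omega(Z_\pm^2)+C_\alpha\delta
\]
for all unit vectors $n$. We commute $Z_\pm$ with $v$ and replace $Z_\pm^2$ by $X_\pm$. For $V_\pm=\re\omega(vX_\pm)\in\R^3$ and $s_\pm=\omega(X_\pm)$ this yields
\[
|V_\pm|\leq us_\pm+\beta\,,\qquad\beta=C\alpha+C_\alpha\delta\,,
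\]
where $C$ does not depend on $\alpha$. Now $V_++V_-=ue_1$ and $s_++s_-=1$. Thus $e_1\cdot V_+\geq us_+-\beta$, and
\[
|V_+-us_+e_1|^2\leq(us_++\beta)^2-2us_+(us_+-\beta)+u^2s_+^2\leq4u\beta+\beta^2\,.
\]
The vector on the left is one half of $\re\omega(vY)-u\,\omega(Y)e_1$. Let $\delta\to0$ and then $\alpha\to0$.
\end{proof}

\section{From the full field to its soft part}\label{s:soft}

\subsection{The scaling}

Write $\eta=(\eta_1,\eta_\perp)\in\R\times\R^2$ and let $S=\{1<|\eta_\perp|<2\}$. The soft modes will live in $\mathfrak s=L^2(S)$, with values in $\C$ for the Nelson model and in $\C^3$ for the Pauli--Fierz model. We set $\nu_0=|\eta|$ and $\nu_j=\eta_j$. On $\Gamma(\mathfrak s)$ let $N=\dG(1)$ and $T=\dG(|\eta|)\geq N$.

The parameter $\varepsilon\leq k_0/3$ runs through the negative powers of $2$. Define
\begin{gather*}
\chi(\eta)=c_0\,e^{-\cosh\eta_1}\one_S(\eta)\,,\qquad\chi_\varepsilon(k)=\one_{\{|k_1|\leq k_0\}}\,\chi(k/\varepsilon)/\varphi(k)\,,\\
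\gamma_\mu(\eta)=\chi(\eta)|\eta|^{-1/2}\pi_\mu(\eta)\,,\qquad\gamma_\mu^\varepsilon=\one_{\{\varepsilon|\eta_1|\leq k_0\}}\,\gamma_\mu\,.
\end{gather*}
The Assumption ensures that $|\chi_\varepsilon|\leq1$. The profile $\chi$ was chosen to be holomorphic in $\eta_1$ and to decay so fast that
\begin{equation}\label{e:tail}
\big\||\eta|^2(\gamma_\mu-\gamma_\mu^\varepsilon)\big\|\leq C\exp\big(-\tfrac14e^{k_0/\varepsilon}\big)\,.
\end{equation}

Consider the isometry
\[
\iota:\mathfrak h\to\mathfrak h\oplus\mathfrak s\,,\qquad\iota f=\Big((1-\chi_\varepsilon^2)^{1/2}f\,,\ \varepsilon^{3/2}(\chi_\varepsilon f)(\varepsilon\,\cdot)\Big)\,.
\]
It intertwines the multiplication by a function $F(k)$ with $F(k)\oplus F(\varepsilon\eta)$, and the second component of $\iota g_\mu$ is $\varepsilon\gamma^\varepsilon_\mu$. This is where the dimension $3$ and the power $|k|^{-1/2}$ enter: the energy, the momentum and the coupling of the soft modes all come with the same factor $\varepsilon$.

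The isometry $J=1\otimes\Gamma(\iota):\mathcal H\to\mathcal H\otimes\Gamma(\mathfrak s)$ maps $\mathcal Q$ into $D(|p|)\cap D(H_f)\cap D(T)$, and $J^*$ maps this space into $\mathcal Q$. On $\mathcal Q$ we have
\begin{equation}\label{e:split}
Jv_j=(v_j^{\mathrm h}\otimes1-\varepsilon\,1\otimes K_j)J\,,\qquad JK=(K^{\mathrm h}\otimes1+\varepsilon\,1\otimes K_0)J\,,
\end{equation}
and the adjoint relations hold for $J^*$. Here $v_j^{\mathrm h}$ and $K^{\mathrm h}$ are $v_j$ and $K$ with $g_\mu$ replaced by $(1-\chi_\varepsilon^2)^{1/2}g_\mu$, and
\[
K_\mu=\dG(\nu_\mu)+\phi(\gamma_\mu^\varepsilon)\qquad\text{on }D(T)\,.
\]

\subsection{The state of the soft modes}

For an operator $X$ on $\Gamma(\mathfrak s)$ we put
\[
\check X=J^*(1\otimes X)J\,,\qquad\omega_\varepsilon(X)=\omega(\check X)\,.
\]

\begin{prop}\label{p:number}
The positive functional $\omega_\varepsilon$ is defined on all forms bounded by a multiple of $N+1$, and $\lim_{\varepsilon\to0}\varepsilon\,\omega_\varepsilon(N)=0$.
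\end{prop}

\begin{proof}
We have $\varepsilon\check N=\varepsilon\,\dG(\chi_\varepsilon^2)\leq\dG(|k|\one_{\{\varepsilon<|k_\perp|<2\varepsilon\}})\leq H_f$, which is bounded on $\Ran\Pi_E$. The shells are disjoint for different $\varepsilon$, so $\sum_\varepsilon\varepsilon\,\omega_\varepsilon(N)\leq\omega(H_f)<\infty$.
\end{proof}

The next result is the approximated equation. It says that $\omega_\varepsilon$ is almost stationary for $K_0-uK_1$, a Hamiltonian with no quartic part. It is essential that the bound does not involve $\|Y\|$.

\begin{prop}\label{p:app}
Let $Y$ be a bounded self-adjoint operator on $\Gamma(\mathfrak s)$ which preserves $D(T)$, and let $Y_\mu=i[K_\mu,Y]$. Assume that the $Y_j$ preserve $D(T)$, and that all the $Y_\mu$ and $[K_\mu,Y_j]$ are bounded with norm at most $M$. Then
\[
|\omega_\varepsilon(Y_0-uY_1)|\leq3M\kappa(\varepsilon)\,.
\]
\end{prop}

\begin{proof}
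By \eqref{e:split}, the operator $\check Y$ is regular, with $i[v_j,\check Y]=-\varepsilon\check Y_j$ and $i[K,\check Y]=\varepsilon\check Y_0$. In the same way $\check Y_j/M$ is $\varepsilon$-slow. Stationarity and \eqref{e:comm} give
\[
0=\varepsilon^{-1}\omega(i[H,\check Y])=\omega_\varepsilon(Y_0)-\sum_j\re\omega(v_j\check Y_j)\,.
\]
We conclude by applying Proposition~\ref{p:classical} to each $\check Y_j/M$.
\end{proof}

\section{The solutions of the approximated equation}\label{s:app}

Up to the tail \eqref{e:tail}, the Hamiltonian $K_0-uK_1$ is
\[
H^{app}=\dG(\theta)+\phi(\gamma)\,,\qquad\theta=|\eta|-u\eta_1\,,\qquad\gamma=\gamma_0-u\gamma_1\,.
\]
As in \cite{Br}, it sends the vacuum to a coherent state, whose parameter at time $t$ is
\[
z_t=-i\int_0^te^{-is\theta}\gamma\dd s\,.
\]
We use both signs of $t$, and write $\sigma=\operatorname{sign}t$. Let $y=i\partial_{\eta_1}$. This is the position of a soft boson relative to the particle, along the direction of motion. We have $i[\eta_1,F(y)]=F'(y)$, and $e^{by}$ acts on holomorphic functions by the shift $\eta_1\mapsto\eta_1+ib$.

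\begin{prop}\label{p:z}
Let $\gamma_*=\gamma/\|\gamma\|$.
\begin{enumerate}
\item If $f$ is the product of $z_t$ or $\gamma_\mu$ with a polynomial in $\eta$ and $|\eta|$, then $\|e^{|y|/2}f\|<\infty$.
\item We have $\theta z_t+\gamma=e^{-it\theta}\gamma$ and $\|e^{\sigma y/2}e^{-it\theta}\gamma\|\leq Ce^{-(u-1)|t|/2}$.
\item The limit $\zeta=\lim_{t\to+\infty}|\langle\gamma_*,z_t-z_{-t}\rangle|$ exists and is positive.
\end{enumerate}
\end{prop}

The proof rests on the following form of the finite speed of propagation.

\begin{lem}\label{l:strip}
For $|\eta_\perp|>1$, the functions $\nu_\mu$ extend holomorphically in $\eta_1$ to the strip $|\im\eta_1|<1$, and there $|\im\nu_\mu|\leq|\im\eta_1|$.
\end{lem}

\begin{proof}
Only $\nu_0$ needs an argument. For $\eta_1=s+ib$ with $|b|<1$, the number $\eta_1^2+|\eta_\perp|^2$ has positive real part. Its square root $\alpha+i\beta$ satisfies $\alpha\beta=sb$ and $\alpha^2-\beta^2>s^2-b^2$. If $|\beta|>|b|$, the first relation gives $|\alpha|\leq|s|$, which contradicts the second.
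\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:z}]
The functions in Point (1) are holomorphic in the strip. They decay like a double exponential, uniformly on $|\im\eta_1|\leq\frac12$. Hence $\|e^{\pm y/2}f\|=\|f(\cdot\pm\frac i2)\|$ is finite.

The identity in Point (2) is obtained by integrating $\partial_se^{-is\theta}\gamma$. On the line $\im\eta_1=\sigma/2$, Lemma~\ref{l:strip} gives $\sigma\im\theta\leq(1-u)/2$. So $|e^{-it\theta}|\leq e^{-(u-1)|t|/2}$ on this line, and the estimate follows.

For Point (3), let $F(s)=\langle\gamma,e^{-is\theta}\gamma\rangle$, so that $\langle\gamma,z_t-z_{-t}\rangle=-i\int_{-t}^tF(s)\dd s$. By Points (1) and (2), $F$ is integrable. It is the Fourier transform of the image under $\theta$ of the measure $|\gamma|^2\dd\eta$. Since $-1-u\leq\partial_{\eta_1}\theta\leq1-u<0$, the map $\eta_1\mapsto\theta$ is a diffeomorphism of $\R$ for each $\eta_\perp$. The image measure thus has a continuous density, and Fourier inversion gives
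\[
\int_\R F(s)\dd s=2\pi\int_{1<|\eta_\perp|<2}\frac{|\gamma|^2}{|\partial_{\eta_1}\theta|}\bigg|_{\theta=0}\dd\eta_\perp\,.
\]
This integral over the Cherenkov cone is positive, because $\gamma$ vanishes nowhere on $S$. For the Pauli--Fierz model, note that $|\pi_1(\eta)|=|\eta_\perp|/|\eta|$.
\end{proof}

\section{Comparison of the soft state with the coherent states}\label{s:comp}

\subsection{Result}

Let $Q_t$ be the orthogonal projection onto the kernel of $a(\gamma_*)-\langle\gamma_*,z_t\rangle$. It expresses that the mode $\gamma_*$ is in the coherent state prescribed by $z_t$.

\begin{prop}\label{p:comp}
There is a constant $C$ such that, for all $t\neq0$,
\[
\limsup_{\varepsilon\to0}\,\omega_\varepsilon(1-Q_t)\leq Ce^{-(u-1)|t|/2}\,.
\]
\end{prop}

We shall apply Proposition~\ref{p:app} to the logarithm of a weighted number operator. For $t>0$ this logarithm measures how far ahead of the particle the foremost boson is. It decreases, because the particle overtakes all bosons, and its commutators stay bounded however many bosons there are. The weight must be turned off at a large distance $R$, since the state may contain radiation arbitrarily far away.

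Fix $t$, and hence $\sigma$. For $R\geq1$ define the functions of $y$
\[
m=\big(e^{-\sigma y}+e^{\sigma y-2R}\big)^{-1}\,,\qquad w=m-\sigma m'=2e^{\sigma y-2R}m^2\,.
\]
They satisfy
\begin{equation}\label{e:m}
m\leq\min\{e^{\sigma y},e^R\}\,,\qquad m^{-1}\leq2e^{|y|}\,,\qquad|m'|\leq m\,,\qquad0\leq w\leq2m\,.
\end{equation}
We set $B=\dG(m)$ and $G_\lambda=(\lambda+B)^{-1}$. For $f\in D(|\eta|)$ let
\[
\|f\|_m=\|m^{1/2}f\|+\sum_\mu\|m^{1/2}\nu_\mu f\|\,.
\]
We use the standard bound $\|a(f)\psi\|\leq\|m^{-1/2}f\|\,\|B^{1/2}\psi\|$ and its consequence
\begin{equation}\label{e:field}
\pm\phi(f)\leq\|m^{-1/2}f\|\,(B+1)\,.
\end{equation}

\subsection{Three estimates}

\begin{lem}\label{l:weight}
For each $\mu$ we have $\pm i[\nu_\mu,m]\leq m$ and $\pm i[\nu_\mu,m']\leq3m$. In particular
\begin{equation}\label{e:mourre}
\sigma\,i[\theta,m]\leq-(u-1)m+uw\,.
\end{equation}
\end{lem}

\begin{proof}
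We compute with forms on functions which are smooth and compactly supported in $y$. These form a core for $|\eta|$. Writing $\nu=\nu_\mu$, we have
\[
\langle\psi,i[\nu,e^{\pm y}]\psi\rangle=2\im\big\langle e^{\pm y/2}\psi,\nu(\eta_1\pm\tfrac i2,\eta_\perp)\,e^{\pm y/2}\psi\big\rangle\,.
\]
By Lemma~\ref{l:strip}, the modulus of this quantity is at most $\|e^{\pm y/2}\psi\|^2$. With $\ell=1/m$ we deduce that $\pm i[\nu,\ell]\leq\ell$ and $\pm i[\nu,\ell']\leq\ell$. The first claim follows from $[\nu,m]=-m[\nu,\ell]m$. The second follows from $m'=-m\ell'm$, the Leibniz rule and $|\ell'|\leq\ell$. Finally, $\sigma\,i[\theta,m]=\sigma\,i[\nu_0,m]-u\sigma m'$ and $\sigma m'=m-w$.
\end{proof}

\begin{lem}\label{l:log}
Let $A=\dG(\nu_j)+\phi(f)$ and $A'=\dG(\nu_\mu)+\phi(f')$, with $\|f\|_m,\|f'\|_m\leq C_0$. For $\Lambda>1$ let $X=-\int_1^\Lambda G_\lambda\dd\lambda$. Then $X$ and $i[A,X]$ preserve $D(T)$,
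\begin{equation}\label{e:dlog}
i[A',X]=\int_1^\Lambda G_\lambda\,i[A',B]\,G_\lambda\dd\lambda\,,
\end{equation}
and the norms of $[A',X]$ and $[A',[A,X]]$ are bounded by a constant which depends only on $C_0$.
\end{lem}

\begin{proof}
We work on the finite particle vectors of $D(T)$. They form a core for $T$, which is preserved by $B$, $G_\lambda$ and $i[A,B]$. We use the formula
\[
i[\dG(\nu)+\phi(f_1),\dG(h)+\phi(f_2)]=\dG(i[\nu,h])+\phi(i\nu f_2)-\phi(ihf_1)-2\im\langle f_1,f_2\rangle\,.
\]
It gives
\[
B_{A'}:=i[A',B]=\dG(i[\nu_\mu,m])-\phi(imf')\,,\qquad B_A:=i[A,B]=\dG(h)-\phi(imf)\,,
\]
where $h$ is $m'$ or $0$, and
\[
B_{A'A}:=i[A',B_A]=\dG(i[\nu_\mu,h])+\phi(\nu_\mu mf)-\phi(ihf')+2\re\langle f',mf\rangle\,.
\]
By Lemma~\ref{l:weight},
\[
\|m^{-1/2}\nu_\mu mf\|\leq\|m^{1/2}\nu_\mu f\|+\|m^{1/2}f\|\,.
\]
Together with \eqref{e:m}, \eqref{e:field} and Lemma~\ref{l:weight} again, this shows that $B_A$, $B_{A'}$ and $B_{A'A}$ are bounded as forms by $C(B+1)$, with $C$ depending only on $C_0$.

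The resolvent identity gives \eqref{e:dlog} and
\[
i\big[A',i[A,X]\big]=\int_1^\Lambda G_\lambda\big(B_{A'A}-B_{A'}G_\lambda B_A-B_AG_\lambda B_{A'}\big)G_\lambda\dd\lambda\,.
\]
For $\lambda\geq1$ we have $\|(B+1)G_\lambda\|\leq1$, and
\[
\int_1^\infty\|(B+1)^{1/2}G_\lambda\psi\|^2\dd\lambda=\|\psi\|^2\,.
\]
The Cauchy--Schwarz inequality now bounds both integrals uniformly in $\Lambda$ and $R$. The choice $A'=T$ shows that $X$ and $i[A,X]$ preserve $D(T)$. The identities extend to $D(T)$ because $A$ and $A'$ are $T$-bounded.
\end{proof}

\begin{lem}\label{l:cut}
Let $m_l$, $w_l$, $B_l$ correspond to $R=8^l$. Then, for every $I\geq1$,
\[
\sum_{l=1}^I\dG(w_l)(1+B_l)^{-1}\leq3N\,.
\]
\end{lem}

\begin{proof}
In the $y$ representation all these operators are multiplications, and
\[
\dG(w)(1+B)^{-1}\leq\dG\big(w/(1+m)\big)\,.
\]
We have $w/(1+m)\leq2$ and $w\leq2\min\{e^{3\sigma y-2R},e^{2R-\sigma y}\}$. Hence $w\leq2e^{-R/2}$ unless $\sigma y\in[R/2,3R]$. These intervals are disjoint for $R=8^l$, so that $\sum_lw_l/(1+m_l)\leq3$.
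\end{proof}

\subsection{Proof of Proposition~\ref{p:comp}}

Throughout the proof $t$ is fixed. The symbol $o(1)$ denotes a quantity which may depend on $t$ and tends to $0$ with $\varepsilon$, uniformly in $\Lambda$ and in $R\leq2^{k_0/\varepsilon}$.

\subsubsection*{Step 1: Translation in phase space}
Let $W=\exp(a^*(z_t)-a(z_t))$, so that $W^*a(f)W=a(f)+\langle f,z_t\rangle$. This unitary operator preserves $D(T)$. Up to additive constants,
\[
W^*K_\mu W=\dG(\nu_\mu)+\phi(f_\mu)\,,\qquad f_\mu=\nu_\mu z_t+\gamma_\mu^\varepsilon\,.
\]
From $m\leq e^R$ and \eqref{e:tail} we get
\[
\|\gamma_\mu^\varepsilon-\gamma_\mu\|_m\leq C\exp\big(\tfrac12\,2^{k_0/\varepsilon}-\tfrac14e^{k_0/\varepsilon}\big)=o(1)\,.
\]
As $m\leq e^{\sigma y}$, Proposition~\ref{p:z} shows that the norms $\|f_\mu\|_m$ are bounded by a constant depending only on $t$. It also shows that $f:=f_0-uf_1$ satisfies
\begin{equation}\label{e:res}
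\|m^{1/2}f\|\leq Ce^{-(u-1)|t|/2}+o(1)\,,
\end{equation}
with $C$ independent of $t$. We put $\tilde\omega(\cdot)=\omega_\varepsilon(W\cdot W^*)$. Since $WNW^*\leq2N+2\|z_t\|^2$, Proposition~\ref{p:number} gives $\varepsilon\,\tilde\omega(N)=o(1)$.

\subsubsection*{Step 2: Use of the stationarity}
Let $Y=WXW^*$, with $X$ as in Lemma~\ref{l:log}. By that lemma, $Y$ satisfies the hypotheses of Proposition~\ref{p:app}, with a constant $M$ depending only on $t$. Thus
\[
\omega_\varepsilon(Y_0-uY_1)=o(1)\,.
\]
On the other hand, \eqref{e:mourre} and \eqref{e:field} give
\[
\sigma\,i[\dG(\theta)+\phi(f),B]\leq-(u-1)B+u\,\dG(w)+\|m^{1/2}f\|\,(B+1)\,.
\]
We insert this in \eqref{e:dlog}. The operator $\dG(w)$ commutes with $B$, and $\int_1^\Lambda G_\lambda^2\dd\lambda=G_1-G_\Lambda$. Therefore
\[
\sigma\,W^*(Y_0-uY_1)W\leq-(u-1)\Big(\frac B{1+B}-\frac B\Lambda\Big)+u\,\frac{\dG(w)}{1+B}+\|m^{1/2}f\|\,.
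\]
We apply $\tilde\omega$ and let $\Lambda\to\infty$, which is possible because $\tilde\omega(B)\leq e^R\tilde\omega(N)<\infty$. With \eqref{e:res} we obtain
\begin{equation}\label{e:main}
(u-1)\,\tilde\omega\Big(\frac B{1+B}\Big)\leq u\,\tilde\omega\Big(\frac{\dG(w)}{1+B}\Big)+Ce^{-(u-1)|t|/2}+o(1)\,.
\end{equation}

\subsubsection*{Step 3: Choice of the cutoff}
Let $I=\lfloor k_0/(3\varepsilon)\rfloor\geq1$, so that $8^I\leq2^{k_0/\varepsilon}$. By Lemma~\ref{l:cut}, for at least one of the values $R=8,8^2,\dots,8^I$ we have
\[
\tilde\omega\Big(\frac{\dG(w)}{1+B}\Big)\leq\frac{3\,\tilde\omega(N)}I=o(1)\,.
\]
We fix such an $R$.

\subsubsection*{Step 4: Restriction to one mode}
Let $N_*=a^*(\gamma_*)a(\gamma_*)$ and let $Q$ be the projection onto its kernel. By \eqref{e:m} we have $N_*\leq C_*B$, with $C_*=2\|e^{|y|/2}\gamma_*\|^2$. The function $s\mapsto s/(1+s)$ is operator monotone and $N_*$ has integer spectrum. Hence
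\[
\frac B{1+B}\geq\frac{N_*}{C_*+N_*}\geq\frac{1-Q}{C_*+1}\,.
\]
Since $WQW^*=Q_t$, the proposition follows from \eqref{e:main} and Step 3.\qed

\section{The derivation of the speed limit for the model}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:main}, Point (1)]
Assume \eqref{e:hyp} and let $t>0$. In the factorization $\Gamma(\mathfrak s)=\Gamma(\C\gamma_*)\otimes\Gamma(\gamma_*^\perp)$, the projections $Q_t$ and $Q_{-t}$ act on the first factor only. There they project onto two coherent vectors, whose scalar product has modulus $\exp(-\frac12|\langle\gamma_*,z_t-z_{-t}\rangle|^2)$. So
\[
Q_t+Q_{-t}\leq1+\exp\big(-\tfrac12|\langle\gamma_*,z_t-z_{-t}\rangle|^2\big)\,.
\]
We apply $\omega_\varepsilon$, let $\varepsilon\to0$ and then let $t\to\infty$. Propositions~\ref{p:comp} and~\ref{p:z} give $2\leq1+e^{-\zeta^2/2}$ with $\zeta>0$, which is false. Hence $u(E)\leq1$ for every $E$.
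\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, Points (2) and (3)]
Now $E$ is arbitrary. Fix $c'\in(1,c)$. By Point (1) there is an $L$ with $u_{E+1}(L)\leq c'$. It suffices to prove Point (2) for large $t$. Let $\beta\in C_0^\infty((0,1);\R)$ with $\int\beta^2=1$, and let $F(\tau)=\int_{-\infty}^\tau\beta^2$. Put $D=(c-c')t$ and
\[
F_s=F\Big(\frac{n\cdot x-r-c's}D\Big)\,,\qquad\beta_s=\beta\Big(\frac{n\cdot x-r-c's}D\Big)\,.
\]
Then $F_0\leq\one_{\{n\cdot x\geq r\}}$ and $F_t\geq\one_{\{n\cdot x\geq r+ct\}}$. Functions of $x$ commute with $K$, and $i[v_j,F_s]=n_j\beta_s^2/D$. So \eqref{e:comm} gives
\[
\frac{\mathrm d}{\mathrm ds}\langle\Psi_s,F_s\Psi_s\rangle=\frac1D\big\langle\beta_s\Psi_s,(n\cdot v-c')\beta_s\Psi_s\big\rangle\,.
\]
The last scalar product is uniformly bounded. On an interval $[s_0,s_0+L]$ it changes by at most $C/t$ when $\beta_s$ is replaced by $\beta_{s_0}$. The operator $\beta_{s_0}/\|\beta\|_\infty$ is $C/t$-slow. By Lemma~\ref{l:limit}, the increase of $\langle\Psi_s,F_s\Psi_s\rangle$ over such an interval is thus at most $C/t^2$. We sum over the $\lfloor t/L\rfloor$ complete intervals in $[0,t]$. The remaining piece contributes at most $C/t$, and Point (2) is proved.

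For Point (3) we may assume by density that $\Psi\in\Ran\Pi_E$ for some $E$. Choose $1<c_2<c_1<c$. The set $\{|x|\geq ct\}$ is covered by finitely many half-spaces $\{n\cdot x\geq c_1t\}$, with directions $n$ independent of $t$. To each of them we apply Point (2), with $c_2$ in place of $c$ and $r=(c_1-c_2)t$. The right hand side tends to $0$ as $t\to\infty$.
\end{proof}

\begin{rem}\label{r:spin}
For an electron with spin, $\mathcal H$ is tensored with $\C^2$ and a term $\sum_j\tau_j\phi(b_j)$ is added to $K$. Here the $\tau_j$ are the Pauli matrices, and $(b_1,b_2,b_3)$ is a real multiple of $ik\wedge(g_1,g_2,g_3)$. This term is $H_f^{1/2}$-bounded and rotation invariant, so Section~\ref{s:max} is unchanged. In \eqref{e:split} it contributes $\varepsilon^2\sum_j\tau_j\otimes\phi(b_j^\varepsilon)$, where the norms $\|b^\varepsilon_j\|_m$ are bounded as in Step 1. The commutators of $\phi(b_j^\varepsilon)$ with $Y$ and $Y_1,Y_2,Y_3$ are then bounded by Lemma~\ref{l:log}, applied to a difference of two operators $A'$. In Proposition~\ref{p:app} the bound becomes $CM(\kappa(C\varepsilon)+\varepsilon)$, and the rest of the proof is the same.
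\end{rem}

\end{document}
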